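# Non-uniqueness for Trudinger's equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p\neq2$ and $n\ge2$, uniqueness and the comparison principle fail for Trudinger's equation. In a ball there is a non-negative Hölder continuous boundary datum attained by a continuum of positive weak solutions, all Hölder continuous up to the boundary. In the other direction, we prove that non-negative solutions are unique if the Hölder exponent of the datum exceeds $(1-2/p)^2$. For $p>4/3$, non-negative solutions of finite energy are unique with no regularity assumption on the datum or the domain.

## 1. Introduction

Let $1<p<\infty$, let $\Omega\subset\mathbb R^n$ be a bounded domain, and let $\Omega_T=\Omega\times(0,T)$, with parabolic boundary $\partial_p\Omega_T$. Put $A(\xi)=|\xi|^{p-2}\xi$. Trudinger's equation [T] is
$$\partial_t(|u|^{p-2}u)=\Delta_pu:=\operatorname{div}A(\nabla u).$$
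As in [LL], a function $u\in L^p_{loc}(0,T;W^{1,p}_{loc}(\Omega))$ is a *subsolution* if
$$\iint\big(-|u|^{p-2}u\,\phi_t+A(\nabla u)\cdot\nabla\phi\big)\le0\qquad\text{for all }0\le\phi\in C_0^\infty(\Omega_T).$$
It is a *supersolution* if the reverse inequality holds, and a *solution* if both hold. Solutions are continuous [BDL]. We say that $u$ has *finite energy* if $u\in L^p(0,T;W^{1,p}(\Omega))$. Hölder continuity refers to the metric given by
$$\|(x,t)\|=\max\{|x_1|,\dots,|x_n|,|t|^{1/p}\}.$$

Whether a solution is determined by its values on $\partial_p\Omega_T$ is a long-standing problem; see [LL, LPS, AP]. The known results all require additional hypotheses.

* Alt and Luckhaus [AL] assume an integrable time derivative. Otto [O] treats finite-energy solutions with time-independent lateral data.
* Lindgren and Lindqvist [LL] prove comparison for non-negative sub- and supersolutions when one of them is bounded away from zero. Bögelein and Strunk [BS] need such a bound only on the lateral boundary.
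* For $p\ge2$ and $C^2$ data, finite-energy solutions are unique. This is due to Lindqvist, Parviainen and Sarsa [LPS] for non-negative solutions, and to Anttila, Lindqvist and Parviainen [ALP] for sign-changing ones.
* Anttila and Parviainen [AP] prove uniqueness of finite-energy solutions in Lipschitz domains when the data are Hölder continuous in time. The exponent must exceed $1/p$ if $p<2$, and $(2p-2)/(3p-2)$ if $p\ge2$.

We show that, without additional hypotheses, the answer is negative.

**Theorem 1.** *Let $n\ge2$, $p\ne2$ and $T>0$. Let $\Omega$ be a bounded Lipschitz domain whose boundary is $C^1$ near some point. There are a Hölder continuous $g\ge0$ on $\partial_p\Omega_T$, a point $z^*\in\Omega_T$, and solutions $u_\lambda$, $1\le\lambda\le2$, which are positive in $\Omega_T$, Hölder continuous on $\overline{\Omega_T}$, and satisfy*
$$u_\lambda=g\ \text{ on }\partial_p\Omega_T,\qquad u_\lambda(z^*)=\lambda .$$

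To my knowledge this is the first counterexample to uniqueness for this problem. It shows that the positive lower bound in the comparison principle of [LL] cannot be removed. The second theorem gives two conditions that restore uniqueness.

**Theorem 2.**

(i) *Let $p>4/3$ and let $\Omega$ be any bounded domain. Let $u\ge0$ be a subsolution and $v\ge0$ a supersolution, both continuous in $\Omega_T$, with $(u-v)_+\in L^p(0,T;W_0^{1,p}(\Omega))$. Suppose that $u(\cdot,t)\to u_0$ and $v(\cdot,t)\to v_0$ in $L^p_{loc}(\Omega)$ as $t\to0$, where $u_0\le v_0$. Then $u\le v$.*

(ii) *Let $p>1$, let $\Omega$ be a bounded $C^1$ domain, and let $g\ge0$ be $\alpha$-Hölder continuous on $\partial_p\Omega_T$ with $\alpha>(1-2/p)^2$. Then at most one non-negative solution in $C(\overline{\Omega_T})$ equals $g$ on $\partial_p\Omega_T$.*

Thus, for $n\geq2$ and $p\ne2$, there is a strictly positive critical Hölder exponent for uniqueness of non-negative solutions, and it is at most $(1-2/p)^2$. Part (i) removes the regularity hypothesis of [AP] for non-negative solutions when $p>4/3$. It also shows that in this range at most one of the solutions $u_\lambda$ has finite energy. We do not settle finite-energy uniqueness for arbitrary data when the solutions change sign or when $p\le4/3$.

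**Idea of the counterexample.** Rapidly oscillating boundary values $h$ act in the interior like a constant $\mathcal M(h)$. For the heat equation $\mathcal M$ is the mean, so Jensen's inequality $\mathcal M(\sqrt h)\le\sqrt{\mathcal M(h)}$ holds. In Sections 3 and 4 we show that for $p\ne2$ it fails by an arbitrarily large factor. In Section 5 we use this at infinitely many scales to keep two solutions apart while their boundary values merge. The combination of lacunary oscillations with a stopping time is inspired by Wolff [W] and by Llorente, Manfredi and Wu [LMW], who worked with the elliptic $p$-Laplacian.

## 2. Preliminaries

Write $z=(x',y,t)$, where $y=x_n$. Let $e$ be the unit vector in the $y$-direction and let $\Sigma=\{y=0\}$. Put
$$Q_r(z_0)=\{\|z-z_0\|<r\},\qquad Q_r=Q_r(0),\qquad r\circ(x,t)=(rx,r^pt).$$
For $\zeta\in\Sigma$ let $Q_r^+(\zeta)=Q_r(\zeta)\cap\{y>0\}$. The equation is invariant under translations, spatial rotations, the dilations $r\circ$, and multiplication by constants.

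We use four known facts.

**(F1) Comparison for positive functions** [LL, Corollary 1]. If a subsolution $u$ and a supersolution $v$ are continuous and strictly positive on a closed cylinder, and $u\le v$ on its parabolic boundary, then $u\le v$.

**(F2) Harnack's inequality** [T, KK, BDL]. Let $K_1,K_2$ be compact subsets of a connected open cylinder, with all times in $K_1$ strictly earlier than all times in $K_2$. Then $\max_{K_1}w\le C\min_{K_2}w$ for every solution $w\ge0$, with $C$ independent of $w$. By the weak Harnack inequality, the positivity set of a continuous supersolution $v\ge0$ in $\Omega_T$ has the form $\Omega\times(t^*,T)$.

**(F3) Existence and regularity** [AL], [BDL, Theorems 1.1 and 1.3]. Let $\Omega$ be Lipschitz, and let $g$ be smooth and positive on $\overline{\Omega_T}$ and constant for $t\le T/8$. There is a solution $u\in C(\overline{\Omega_T})$ with $u=g$ on $\partial_p\Omega_T$ and $\min g\le u\le\max g$. It is constant for $t\le T/8$. It satisfies a Hölder estimate on $\overline{\Omega_T}$ that depends on $g$ only through a Hölder exponent and the corresponding norm.

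**(F4) Elliptic subsolutions** [JLM], [HKM, Chapter 7]. Let $Z(x)$ be bounded and upper semicontinuous. Suppose that $\Delta_p\phi\ge0$ wherever a $C^2$ function $\phi$ touches $Z$ from above with $\nabla\phi\ne0$. Then $Z\in W^{1,p}_{loc}$, $\Delta_pZ\ge0$ weakly, and $Z$ equals its essential upper limit at every point.

For $\phi>0$ put $\mathcal T\phi=(p-1)\phi^{p-2}\phi_t-\Delta_p\phi$. The first lemma follows the argument of [LL, Section 6].

**Lemma 3.** *Suppose that $\phi\in C^2$ touches a solution $w$ from above at $z_0$, with $w(z_0)>0$ and $\nabla\phi(z_0)\ne0$. Then $\mathcal T\phi(z_0)\le0$. If it touches from below, then $\mathcal T\phi(z_0)\ge0$.*

*Proof.* Suppose $\mathcal T\phi(z_0)>0$ in the first case. After adding $|z-z_0|^4$, $\phi$ is a positive supersolution in a small cylinder around $z_0$, and $\phi>w$ on its boundary. Then $\lambda\phi\ge w$ on that boundary for some $\lambda<1$, and (F1) gives a contradiction at $z_0$. The second case is symmetric. ∎

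This implies the **maximum principle** in any bounded open set $O\subset\{t<T\}$: a solution $0\le w\in C(\overline O)$ is bounded by its supremum over $\partial O\cap\{t<T\}$. Otherwise a function $\text{const}+\varepsilon((T-t)^{-1}-e^{x_1})$ would touch $w$ from above at an interior point where $w>0$.

**Lemma 4.** *There is $C_0=C_0(n,p)\ge1$ with the following property. Let $z_0=(x_0',y_0,t_0)$, let $O\subset Q_r(z_0)\cap\{y>y_0\}$ be open, and let $0\le w\in C(\overline O)$ be a solution in $O$. Let $b\geq 0$ and $z\in\overline O$.*

(a) *If $w\le M$ in $O$ and $w\le b$ on $\partial O\cap Q_r(z_0)$, then $w(z)\le b+C_0M\|z-z_0\|/r$.*

(b) *If $w>0$ in $O$ and $w\ge b$ on $\partial O\cap Q_r(z_0)$, then $w(z)\ge b\,(1-C_0\|z-z_0\|/r)$.*

*Proof.* Assume $z_0=0$ and $r=1$. Fix an even integer $j\ge1/(p-1)$ and put $\sigma=(y+|x'|^2+t^j)/\kappa$, with $\kappa=\kappa(n,p)$ small. The set $\{y\ge0,\ \sigma\le1\}$ is compact in $Q_1$. On it,
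$$|\nabla\sigma|\ge\kappa^{-1},\qquad|\Delta_p\sigma|\le C\kappa^{1-p},\qquad|\sigma_t|\le j\kappa^{-1}\sigma^{1-1/j}.$$
We also have $\Delta_pF(\sigma)=|F'|^{p-2}\big((p-1)F''|\nabla\sigma|^p+F'\Delta_p\sigma\big)$ wherever $F'\ne0$.

(a) Assume $M=1$ and take $F(\sigma)=2\sigma-\sigma^2/2$. Suppose that the maximum $b'$ of $w-F(\sigma)$ on $\overline O\cap\{\sigma\le1\}$ exceeds $b$. Then $\phi=b'+F(\sigma)$ touches $w$ from above at an interior point, where $0<\sigma\le\phi\le1$. There $\mathcal T\phi\ge c\kappa^{-p}-C\kappa^{-1}>0$, contradicting Lemma 3. Hence $w\le b+2\sigma$ in $\overline O$.

(b) Assume $b=1$ and take $F(\sigma)=(1-\sigma)^2$. If the maximum $\lambda$ of $F(\sigma)/w$ on the same set exceeds $1$, then $F(\sigma)$ touches $\lambda w$ from below at an interior point. There
$$\mathcal TF(\sigma)\le(1-\sigma)^{p-2}(C\kappa^{-1}-c\kappa^{-p})<0,$$
again a contradiction. Hence $w\ge1-2\sigma$ in $\overline O$.

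Finally, $\sigma\le C\|z\|$ on $\overline{Q_1}$. ∎

When we apply Lemma 4 to a larger open set, we mean its intersection with $Q_r(z_0)$.

## 3. One boundary function and two time scales

In Sections 3–5 we assume $p\ne2$. In this section the spatial variables are $(x,y)\in\mathbb R^2$ and time is denoted by $s$.

We start from the separable $p$-harmonic function used in [W]. Define
$$\vartheta'(x)=\frac{p-1}{\sin^2\vartheta+(p-1)\cos^2\vartheta},\quad\vartheta(0)=0,\qquad\varrho=\exp\Big(\frac{2-p}{2(p-1)}\sin^2\vartheta\Big).$$
The function $\varphi_0=\varrho\sin\vartheta$ is smooth and periodic. Differentiation gives
$$\varphi_0'=\varrho\cos\vartheta,\qquad(\varrho^{p-1}\cos\vartheta)'=-(p-1)\varrho^{p-1}\sin\vartheta.$$
Therefore $\varphi(x,y)=e^{-y}\varphi_0(x)$ satisfies $\Delta_p\varphi=0$ and $\nabla\varphi\ne0$ everywhere.

**Lemma 5.** *Let $c_+=1$ and $c_-=2^{p-2}$. There are smooth functions $f(x,s)$ and $V_\pm(x,y,s)$, $0\le y\le2$, with common periods in $x$ and in $s$, such that $\nabla V_\pm\ne0$ and*

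1. $\pm(c_\pm\partial_sV_\pm-\Delta_pV_\pm)>0$ *for* $0\le y\le2$;
2. $\pm(V_\pm-f)>0$ *for* $y=0$;
3. *the functions $D_\pm=\pm(V_\pm-\varphi)$ satisfy* $\max_{y=1}D_\pm<\min\{0,\ \min_{y=2}D_\pm\}$.

*Proof.* We add to $\varphi$ a boundary layer that oscillates in time. Its mean effect depends on $c_\pm$.

Write $A_{ij}=\partial A_i/\partial\xi_j$. With $\xi=\nabla\varphi(x,0)=(\varphi_0',-\varphi_0)$, put
$$k(x)=A_{22}(\xi)>0,\qquad q(x)=\partial_{\xi_2}A_{22}(\xi)=(p-2)\xi_2|\xi|^{p-6}\big(3\xi_1^2+(p-1)\xi_2^2\big).$$
Choose a smooth $\chi(x)\not\equiv0$, with the period of $\varphi_0$, supported in $\{\varphi_0>0\}$. Set
$$m=\frac{q\chi^2}{4k^{3/2}},\qquad m_0=\tfrac12\big(\sqrt{c_+}-\sqrt{c_-}\big)m.$$
On the support of $\chi$, both $q$ and $\sqrt{c_+}-\sqrt{c_-}$ have the sign of $2-p$. Hence $m_0\ge0$ and $m_0\not\equiv0$.

*The outer correction.* The operator $\mathcal L=\operatorname{div}(DA(\nabla\varphi)\nabla\,\cdot\,)$ has smooth coefficients and is uniformly elliptic for $0\le y\le2$. Let $\omega(x,y)$ be the $x$-periodic solution of
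$$\mathcal L\omega=-\eta,\qquad\omega(x,0)=2\eta-m_0(x),\qquad\omega(x,2)=0.$$
For $\eta=0$, the strong maximum principle gives $\max_{y=1}\omega<0$. Fix $\eta>0$ so small that this still holds.

*The boundary layer.* For $c=c_\pm$, put $\beta(x)=\sqrt{c/k(x)}$ and $E=e^{2iS-(1+i)\beta Y}$. Define functions of $(x,Y,S)$ by
$$P_1=\chi\operatorname{Re}E,\qquad P_2=\sqrt c\,m\Big[e^{-2\beta Y}+\operatorname{Re}\Big((1+i)\big(E^2-e^{4iS-\sqrt2(1+i)\beta Y}\big)\Big)\Big].$$
We have $(P_{1,Y})^2=\chi^2\beta^2[e^{-2\beta Y}+\operatorname{Re}(iE^2)]$. Direct differentiation gives
$$
\begin{aligned}
cP_{1,S}-kP_{1,YY}&=0,\\
cP_{2,S}-kP_{2,YY}&=q\chi^2\beta^3\big[-e^{-2\beta Y}+\operatorname{Re}((1-i)E^2)\big]=qP_{1,Y}P_{1,YY}.
\end{aligned}\tag{1}
$$
At $Y=0$ we have $P_1=\chi\cos2S$ and $P_2=\sqrt c\,m$.

Fix $\beta_0>0$ smaller than $\min\beta$ for both values of $c$, and put $\mathcal E=e^{-\beta_0Y}$. The functions $P_1,P_2$ and their derivatives are $O(\mathcal E)$, even after multiplication by $1+Y$. For small $\varepsilon>0$ let $Y=y/\varepsilon^2$ and $S=s/\varepsilon^4$, and define
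$$V_\pm=\Phi+B,\qquad\Phi=\varphi\pm\varepsilon^4\omega,\qquad B=\varepsilon^3P_1+\varepsilon^4(P_2\mp\eta\mathcal E).$$
Then $\nabla V_\pm\neq0$. Uniformly in the strip,
$$\nabla B=(0,\varepsilon P_{1,Y})+O(\varepsilon^2\mathcal E),\qquad B_{xx},B_{xy}=O(\varepsilon\mathcal E),$$
$$B_{yy}=\varepsilon^{-1}P_{1,YY}+P_{2,YY}\mp\eta\beta_0^2\mathcal E.$$
Since $\Delta_pV=\sum A_{ij}(\nabla V)\partial_{ij}V$, it follows that
$$\Delta_pV_\pm=\Delta_p\Phi+A_{22}(\nabla V_\pm)B_{yy}+O(\varepsilon\mathcal E).$$
Taylor's formula gives
$$\Delta_p\Phi=\mp\eta\varepsilon^4+O(\varepsilon^8),\qquad A_{22}(\nabla V_\pm)=k+\varepsilon qP_{1,Y}+O(\varepsilon^2(1+Y)).$$
Using $\partial_sV_\pm=\varepsilon^{-1}P_{1,S}+P_{2,S}$ and (1), we obtain
$$\pm(c_\pm\partial_sV_\pm-\Delta_pV_\pm)=\eta\varepsilon^4+O(\varepsilon^8)+\big(\eta\beta_0^2A_{22}(\nabla V_\pm)+O(\varepsilon)\big)\mathcal E.$$
This is positive for small $\varepsilon$, which proves property 1.

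Put
$$f=\varphi_0+\varepsilon^3\chi\cos2S+\tfrac12\varepsilon^4\big(\sqrt{c_+}+\sqrt{c_-}\big)m.$$
Then $V_\pm-f=\pm\eta\varepsilon^4$ at $y=0$, which is property 2. For $y\ge1$ we have $D_\pm=\varepsilon^4(\omega+o(1))$, which gives property 3. ∎

## 4. Failure of Jensen's inequality

We return to $\mathbb R^n$, $n\ge2$. The variable $x$ of Section 3 is now $x_1$.

**Definition.** Let $h:\Sigma\to(0,\infty)$ be uniformly continuous, bounded, and bounded away from zero. We call $h$ a *$\Lambda$-pattern* if there is $L>0$ such that, for every $M$, there is $R>L$ with the following property. For each $\zeta\in\Sigma$ and each positive $w\in C(\overline{Q_R^+(\zeta)})$ that is a solution in $Q_R^+(\zeta)$:

* **(P1)** if $w\le M$ everywhere and $w\le h$ on $\Sigma$, then $w(\zeta+Le)\le1$;
* **(P2)** if $w\ge\sqrt h$ on $\Sigma$, then $w(\zeta+Le)\ge\Lambda$.

**Proposition 6.** *A $\Lambda$-pattern exists for every $\Lambda>1$.*

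*Proof.* Steps 1–4 produce a pattern for some $\Lambda>1$. Step 5 makes $\Lambda$ large.

*Step 1: choice of $h$.* For small $\mu>0$ put
$$s=\frac{\mu^{p-2}}{p-1}\,t,\qquad h=1+\mu f(x_1,s),\qquad\mu_+=\mu,\quad\mu_-=\mu/2.$$
Any function $\phi=\text{const}+\mu_\pm V_\pm(x_1,y,s)$ satisfies, where it is positive,
$$\mathcal T\phi=\mu_\pm^{p-1}\big(c_\pm\phi^{p-2}\partial_sV_\pm-\Delta_pV_\pm\big).$$
Also $\sqrt h=1+\mu_-f+O(\mu^2)$. By Lemma 5 we can therefore fix $\mu$ so that $\mu\|f\|_\infty\le1/2$ and
$$\pm\mathcal T\phi>0\quad\text{wherever }|\phi-1|\le\mu\|f\|_\infty,\tag{2}$$
$$h<1+\mu_+V_+\quad\text{and}\quad\sqrt h>1+\mu_-V_-\quad\text{on }\Sigma.\tag{3}$$

*Step 2: extremal functions.* Fix $M$; we may assume $M\ge2$. For $z=\zeta+ye$ with $\zeta\in\Sigma$ and $0\le y<R$, let $W_R^+(z)$ be the supremum of $w(z)$ over all $w$ on $Q_R^+(\zeta)$ satisfying the hypotheses of (P1). Let $W_R^-(z)$ be the corresponding infimum for (P2). Take the half-relaxed limits of Barles and Perthame,
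$$W^+(z)=\limsup_{R\to\infty,\ z'\to z}W_R^+(z'),\qquad W^-(z)=\liminf_{R\to\infty,\ z'\to z}W_R^-(z').$$
All these functions depend only on $(x_1,y,t)$ and are periodic in $x_1$ and $t$. The functions $\pm W^\pm$ are upper semicontinuous.

The constants $\min h$ and $\max\sqrt h$ are admissible in (P1) and (P2), respectively. Together with Lemma 4, this gives
$$\min h\le W^+\le\max h,\qquad\min\sqrt h\le W^-\le\max\sqrt h.$$
In particular $|W^\pm-1|\le\mu\|f\|_\infty$. Lemma 4 with small radii gives $W^+\le h$ and $W^-\ge\sqrt h$ on $\Sigma$.

In $\{y>0\}$, the conclusion of Lemma 3 holds for functions touching $W^+$ from above or $W^-$ from below. To see this, let $\phi$ touch $W^+$ from above at $z_0$; we may assume that the touching is strict. Choose $R_j\to\infty$, $z_j\to z_0$ and admissible $w_j$ with $w_j(z_j)\to W^+(z_0)$. Near $z_0$ we have $w_j\le W^+_{R_j-1}$. Hence $w_j-\phi$ has local maxima tending to $0$ at points tending to $z_0$. Apply Lemma 3 at these points and pass to the limit. The argument for $W^-$ is the same.

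*Step 3: a maximum principle at infinity.* Define
$$d_\pm(y)=\max_{x_1,t}\ \pm(W^\pm-1-\mu_\pm\varphi).$$
We claim that
$$d_\pm(y)\le d_\pm(1)\qquad\text{for }y\ge1.\tag{4}$$

By Step 2, (F4) applies to the positive bounded function $Z(x_1,y)=2+\max_t(\pm W^\pm)$. Regard $x_1$ as a variable on a circle. Caccioppoli's inequality $\int\chi^p|\nabla Z|^p\le p^p\int Z^p|\nabla\chi|^p$, with cutoffs $\chi(y)$, shows that $\nabla Z\in L^p(\{y>1\})$.

Let $P=\text{const}\pm\mu_\pm\varphi$, with any constant such that $P>Z$ on $y=1$. Then $(Z-P)_+$ vanishes near $y=1$. In $\{y>1\}$, test $\Delta_pZ\ge0=\Delta_pP$ with $(1-y/r)_+(Z-P)_+$. Hölder's inequality gives
$$\int_{\{y>1,\ Z>P\}}(1-y/r)_+\big(A(\nabla Z)-A(\nabla P)\big)\cdot\nabla(Z-P)\le Cr^{1/p-1}.$$
Letting $r\to\infty$ yields $\nabla(Z-P)_+=0$. Thus $Z\le P$ almost everywhere in $\{y>1\}$, and hence everywhere there by (F4). This proves (4).

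*Step 4: comparison in the strip.* Let $\Theta$ be the maximum of $\pm(W^\pm-1-\mu_\pm V_\pm)$ over $0\le y\le2$. By (2) and Step 2, it is not attained in $0<y<2$. If it were attained on $y=2$, property 3 of Lemma 5 would give
$$d_\pm(2)\ge\Theta+\mu_\pm\min_{y=2}D_\pm>\Theta+\mu_\pm\max_{y=1}D_\pm\ge d_\pm(1),$$
contradicting (4). So it is attained on $\Sigma$, and $\Theta<0$ by (3). Consequently
$$d_\pm(y)\le\mu_\pm\max_{y=1}D_\pm<0\qquad(y\ge1).$$
This bound does not depend on $M$. Since $\varphi\to0$ as $y\to\infty$, there are $L$ and $\Lambda>1$, independent of $M$, such that $W^+<1$ and $W^->\Lambda$ on $y=L$. By periodicity and compactness, the same inequalities hold for $W_R^\pm$ when $R$ is large. Thus $h$ is a $\Lambda$-pattern.

*Step 5: products.* Let $h_i$ be a $\Lambda_i$-pattern with height $L_i$, for $i=1,2$, and let $\theta>1$. It suffices to construct a $(\Lambda_1\Lambda_2/\theta)$-pattern.

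Put $M_0=2\sup h_1\sup h_2$. Let $R_1$ be the radius for $h_1$ and the bound $M_0$. Let $R_2$ be the radius for $h_2$ and the bound $M_0/\inf h_1$. Choose $\ell>0$ so small that $h_1$ varies by a factor of at most $\theta$ over distances up to $\ell R_2$. Set
$$h(\zeta)=\theta^{-1}h_1(\zeta)\,h_2(\ell^{-1}\circ\zeta),\qquad L=L_1+\ell L_2.$$

Let $w$ satisfy the hypotheses of (P1) for $h$. If $R$ is large in terms of $M$, Lemma 4(a) gives $w\le M_0$ in $Q^+_{R_1+\ell R_2}(\zeta)$. For $\zeta'\in\Sigma$ with $\|\zeta'-\zeta\|\le R_1$, apply (P1) for $h_2$ to a dilate of $w/h_1(\zeta')$. This gives
$$w(\zeta'+\ell L_2e)\le h_1(\zeta').$$
Now (P1) for $h_1$, applied above the plane $y=\ell L_2$, gives $w(\zeta+Le)\le1$.

If instead $w\ge\sqrt h$ on $\Sigma$, two applications of (P2) give first $w(\zeta'+\ell L_2e)\ge\theta^{-1}\Lambda_2\sqrt{h_1(\zeta')}$ and then $w(\zeta+Le)\ge\Lambda_1\Lambda_2/\theta$. ∎

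## 5. Proof of Theorem 1

### 5.1. Constants

We choose constants in the following order.

* Let $\delta=1/(32C_0)$.
* Let $\Lambda=\Lambda(n,p)$ be large, as specified in the proof of Lemma 8. Let $h$ be a $\Lambda$-pattern with height $L$.
* Let $M=2+\sup h$, and let $R$ be the radius of the pattern for the bound $4M$.
* Let $\rho=\delta/(256C_0MR)$ and $H(\zeta)=\frac18h(\rho^{-1}\circ\zeta)$.
* Let $\ell>0$ be so small that $3\ell\le\rho L$, that $10C_0M\sqrt\ell\le\inf H$, and that $H$ varies by a factor of at most $3/2$ over distances up to $6\sqrt\ell$.

Then
$$y_1:=3\ell+\rho L\le\frac{\delta}{128C_0M}.\tag{5}$$

### 5.2. The boundary datum

We construct a tree. A node $\nu$ of generation $k$ has a centre $z_\nu\in\partial\Omega\times(0,T)$, a radius $r_\nu=r_0\ell^k$, and two boxes
$$B_\nu=Q_{r_\nu}(z_\nu),\qquad B'_\nu=Q_{\delta r_\nu}(z_\nu).$$
It also carries two weights, $a_\nu>0$ and $b_\nu=4\cdot2^{-k}\sqrt{a_\nu}$. The weight $a_\nu$ will be an upper bound for one solution, and $b_\nu/2$ a lower bound for another. The *coordinates of $\nu$* are $r_\nu^{-1}\circ(z-z_\nu)$. In them $B_\nu=Q_1$ and $B_\nu'=Q_\delta$.

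The root has weight $a=1$ and centre $(x_0,T/2)$, where $\partial\Omega$ is $C^1$ near $x_0$. Rotate so that $e$ is the inner normal there. Take $r_0$ so small that:

* the closed root box lies in $\{T/4<t<T\}$;
* in the coordinates of any box centred on the lateral boundary and contained in the root box, $\Omega_T\cap\overline{Q_1}$ is the region above a graph lying in $\{|y|<\delta\ell/4\}$.

A node is *stopped* if $b_\nu\le a_\nu/8$. A stopped node has no children. Every other node, including the root, has one child for each point of the finite set
$$\mathcal G=\big\{\zeta\in(3\ell)\circ(\mathbb Z^{n-1}\times\{0\}\times\mathbb Z):\ \|\zeta\|\le\delta/2\big\}.$$
In the coordinates of $\nu$, the centre of this child is the lateral boundary point with the same $(x',t)$ as $\zeta$. Its weights are
$$a_{\rm child}=a_\nu H(\zeta),\qquad b_{\rm child}=\tfrac12b_\nu\sqrt{H(\zeta)}.$$
Its closed box lies in $Q_{2\ell}(\zeta)\subset Q_\delta$. Closed boxes of siblings are disjoint.

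An unstopped node of generation $k$ satisfies $b_\nu>a_\nu/8=4^kb_\nu^2/128$, that is,
$$b_\nu<\varepsilon_k:=128\cdot4^{-k}.\tag{6}$$
Every parent is unstopped, so $b_\nu\le C4^{-k}$ for all nodes.

Choose $\psi\in C_0^\infty(Q_1)$ with $0\le\psi\le1$ and $\psi=1$ on $Q_{1/2}$. Choose a smooth function $g_0(t)\in[0,1]$ equal to $1$ for $t\le T/8$ and to $0$ for $t\ge T/4$. Define
$$g_K(z)=g_0(t)+\sum_{\substack{\nu\text{ stopped}\\ \text{generation}\le K}}b_\nu\,\psi\big(r_\nu^{-1}\circ(z-z_\nu)\big).$$
The summands have disjoint supports. Moreover $b_\nu\le Cr_\nu^{\alpha}$, where $\alpha\in(0,1)$ is defined by $\ell^\alpha=1/4$. Hence the smooth functions $g_K$ are uniformly $\alpha$-Hölder continuous and converge uniformly to a function $g\ge0$.

For $\varepsilon>0$, let $u_{K,\varepsilon}$ be the solution from (F3) with datum $g_K+\varepsilon$. Put $z_\nu^*=z_\nu+\delta r_\nu e\in\partial B_\nu'$, and let $z^*$ be this point for the root.

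In the next two lemmas $K$ is fixed and the tree is cut off at generation $K$. Its *leaves* are the stopped nodes and the nodes of generation $K$. Inequalities on the boundary of a box refer to the part lying in $\overline{\Omega_T}$.

### 5.3. The upper bound

**Lemma 7.** *For all sufficiently small $\varepsilon>0$, we have $u_{K,\varepsilon}(z^*)\le1$.*

*Proof.* Take $\varepsilon\le a_\nu\min\{1/8,\inf H\}$ for each of the finitely many nodes. Put
$$m=\max_\nu\ a_\nu^{-1}\max_{\partial B_\nu'}u_{K,\varepsilon}.$$
It suffices to show $m\le1$. Suppose that $m>1$, and let $w=u_{K,\varepsilon}/m$. Then $w\le a_\nu$ on each $\partial B_\nu'$, and $w\le g_K+\varepsilon$ on $\partial_p\Omega_T$. We prove that for every $\nu$,
$$w\le2a_\nu\ \text{ on }\partial B_\nu,\qquad w\le a_\nu/2\ \text{ on }\partial B'_\nu.\tag{7}$$
The second inequality contradicts the definition of $m$.

For the root, the first inequality follows from the maximum principle in $\Omega_T\setminus\overline{B'_{\rm root}}$. Suppose that it holds for $\nu$. We deduce the second inequality for $\nu$ and the first for its children. Use the coordinates of $\nu$ and replace $w$ by $w/a_\nu$.

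*Case 1: $\nu$ is a leaf.* Put $O'=\Omega_T\cap Q_1$. Then
$$w\le\tfrac14\ \text{ on }\partial O'\cap Q_1,\qquad w\le2\ \text{ on }\partial O'.\tag{8}$$
The maximum principle gives $w\le2$ in $O'$. Lemma 4(a), with centre $-\ell e$ and radius $1/2$, gives $w\le\frac14+8C_0\delta=\frac12$ on $\partial Q_\delta$.

*Case 2: $\nu$ has children.* Let $O$ be $\Omega_T\cap Q_1$ with the closed inner boxes $\overline{B'_{\rm child}}$ removed. At each point of $\partial O\cap Q_1$, one of the following holds:

* $w\le\min\{1/8,\inf H\}$;
* the point lies in the box of the child belonging to some $\zeta'\in\mathcal G$, and $w\le H(\zeta')$.

In particular $w\le M$ in $O$, by the maximum principle. For $\zeta\in\Sigma\cap Q_{1/2}$, Lemma 4(a) with centre $\zeta-\ell e$ and radius $\sqrt\ell$ gives
$$w\le\tfrac32H(\zeta)+5C_0M\sqrt\ell\le2H(\zeta)\qquad\text{in }\overline O\cap Q_{4\ell}(\zeta).$$
This proves the first inequality in (7) for the children.

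It also gives $4w(\zeta+3\ell e)\le h(\rho^{-1}\circ\zeta)$. Apply (P1) to $4w$, at scale $\rho$, above the plane $y=3\ell$. We get $w(\zeta+y_1e)\le1/4$ for $\|\zeta\|\le\delta$. Thus $w\le1/4$ on the upper face of the thin box
$$\Pi=\{\zeta+ye:\ \zeta\in\Sigma,\ \|\zeta\|\le3\delta/4,\ |y|\le y_1\}\subset Q_\delta.$$
This box contains the boxes of all the children, and its lower face lies outside $\overline{\Omega_T}$.

If $\|\zeta\|=3\delta/4$, then $Q_{\delta/8}(\zeta-\ell e)$ meets no child's box. Lemma 4(a) and (5) therefore give
$$w\le\tfrac18+16C_0My_1/\delta\le\tfrac14$$
on the remaining faces of $\Pi$. Hence (8) holds for $O'=(\Omega_T\cap Q_1)\setminus\Pi$, and we conclude as in Case 1. ∎

### 5.4. The lower bound

**Lemma 8.** *We have $u_{K,\varepsilon_K}(z^*)\ge2$.*

*Proof.* We show by induction, starting from the leaves, that $u_{K,\varepsilon_K}(z_\nu^*)\ge b_\nu/2$. Since $b_{\rm root}=4$, this proves the lemma. Use the coordinates of $\nu$ and put $w=u_{K,\varepsilon_K}/b_\nu$. We must show that $w(\delta e)\ge1/2$.

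Let $\nu$ be a leaf. Then $w\ge1$ on the lateral boundary in $Q_{1/2}$. This follows from the definition of $g_K$ if $\nu$ is stopped, and from (6) otherwise. Lemma 4(b), with centre $-\ell e$ and radius $1/4$, gives $w(\delta e)\ge1-8C_0\delta\ge1/2$.

Now let $\nu$ have children, and let $\zeta\in\Sigma$ with $\|\zeta\|\le\delta/4$. Choose $\zeta'\in\mathcal G$ whose spatial coordinates are within $3\ell$ of those of $\zeta$, and whose time is earlier by an amount between $(3\ell)^p$ and $2(3\ell)^p$. By induction, $w\ge\frac14\sqrt{H(\zeta')}$ at the corresponding point $z^*_{\rm child}$. That point has height between $3\delta\ell/4$ and $5\delta\ell/4$, and $w$ is a solution in $Q_1\cap\{y>\delta\ell/4\}$. Harnack's inequality at scale $\ell$ gives
$$w(\zeta+3\ell e)\ge c_1\sqrt{h(\rho^{-1}\circ\zeta)},\qquad c_1=c_1(n,p)>0.$$
By (P2), $w(\zeta+y_1e)\ge c_1\Lambda$ for $\|\zeta\|\le\delta/8$.

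Put $\delta_1=\delta/(16C_0)$, so that $y_1<\delta_1/2$. Lemma 4(b) in $Q_{\delta/8}(y_1e)\cap\{y>y_1\}$ gives $w\ge c_1\Lambda/2$ at the point $(x',y,t)=(0,\delta_1,-\delta_1^p)$. Harnack's inequality in $Q_1\cap\{y>\delta_1/2\}$ now gives
$$w(\delta e)\ge c_1c_2\Lambda/2,\qquad c_2=c_2(n,p)>0.$$
The constants $c_1,c_2$ depend only on $n$ and $p$. We may therefore take $\Lambda>\max\{1,1/(c_1c_2)\}$ in Section 5.1, which closes the induction. ∎

### 5.5. Passage to the limit

For $0<\varepsilon<\varepsilon'$, (F1) gives
$$u_{K,\varepsilon}\le u_{K,\varepsilon'}\le(\varepsilon'/\varepsilon)\,u_{K,\varepsilon}.$$
Thus $u_{K,\varepsilon}(z^*)$ is continuous in $\varepsilon>0$. Fix $\lambda\in[1,2]$. By Lemmas 7 and 8, for each $K$ there is $\varepsilon\in(0,\varepsilon_K]$ such that $w_K:=u_{K,\varepsilon}$ satisfies $w_K(z^*)=\lambda$.

By (F3), a subsequence of $(w_K)$ converges uniformly on $\overline{\Omega_T}$ to a Hölder continuous function $u_\lambda$. We have $u_\lambda(z^*)=\lambda$. Since $\varepsilon_K\to0$, we also have $u_\lambda=g$ on $\partial_p\Omega_T$. As $w_K\ge1$ for $t\le T/8$, (F2) shows that $u_\lambda>0$ in $\Omega_T$.

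It remains to check that $u_\lambda$ is a solution. The functions $U_K=w_K^{p-1}$ satisfy
$$\partial_tU_K=\operatorname{div}\big(\kappa_KA(\nabla U_K)\big),\qquad\kappa_K=(p-1)^{1-p}U_K^{2-p}.$$
Along the subsequence, $\kappa_K$ converges locally uniformly to a positive function. Let $0\le\chi\in C_0^\infty(\Omega_T)$. Testing with $\chi^pU_K$, using Steklov averages, bounds $\nabla U_K$ in $L^p_{loc}$. Testing the difference of two equations with $\chi(U_K-U_J)$ then gives
$$\iint\chi\,\big(A(\nabla U_K)-A(\nabla U_J)\big)\cdot\nabla(U_K-U_J)\to0\qquad(J,K\to\infty).$$
So the gradients converge in $L^p_{loc}$, and we may pass to the limit in the equation. Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

Both parts follow from an estimate in which no derivatives of $u$ or $v$ appear.

**Proposition 9.** *Suppose that $(1-2/p)^2<(p-1)/m<1$. There are $N$ and $C$, depending only on $m$ and $p$, with the following property. Let $u\ge0$ be a continuous subsolution and $v\ge0$ a continuous supersolution in $\Omega_T$. Let $\chi\in W^{1,p}(\Omega)$ have compact support, with $0\le\chi\le1$. Then for $0<t_1<t_2<T$,*
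$$\Big[\int_\Omega\chi^p\big(u^{m/N}-v^{m/N}\big)_+^N\,dx\Big]_{t_1}^{t_2}\le C\int_{t_1}^{t_2}\!\!\int_\Omega(u-v)_+^m|\nabla\chi|^p\,dx\,dt.\tag{9}$$

*Proof.* We may assume $v>0$. Indeed, by (F2), $v$ vanishes up to some time $t^*$ and is positive afterwards. Before $t^*$, we replace $v$ by a positive constant and let the constant tend to zero. The estimates on the two time intervals can then be added, by continuity.

Put $d=m/(p-1)>1$ and $\theta=4(p-1)/p^2\le1$. The hypothesis says that $\theta d/(d-1)>1$. Choose $N\ge m+p+2$ so large that
$$\gamma:=\frac d{d-1}\Big(1-\frac1N\Big)\quad\text{satisfies}\quad\theta\gamma>1.$$
Let $U=u^{p-1}$, $V=v^{p-1}$ and $\Psi(U,V)=(U^{d/N}-V^{d/N})_+^N$. This function is $C^2$ for $U\ge0$, $V>0$.

Where $u>v$, put $s=(v/u)^{m/N}$ and $J=d(d-1)u^m(1-s)^{N-2}$. Then
$$U\Psi_U=d\,u^m(1-s)^{N-1},\qquad V\Psi_V=-s\,U\Psi_U,\qquad UV\Psi_{UV}=-J\gamma s,$$
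$$U^2\Psi_{UU}=J(\gamma s+1-s),\qquad V^2\Psi_{VV}=J\big(\gamma s-s(1-s)\big).$$
We use the identity
$$s(X-Y)^2+(1-s)(X^2-sY^2)=(X-sY)^2.\tag{10}$$
It shows that the Hessian form of $\Psi$, evaluated at $(UX,VY)$, equals $J[(\gamma-1)s(X-Y)^2+(X-sY)^2]$. Thus $\Psi$ is convex.

As in [AL], convexity compensates for the missing time derivatives. We have
$$\Psi(t)-\Psi(t-\tau)\le\Psi_U(t)\big(U(t)-U(t-\tau)\big)+\Psi_V(t)\big(V(t)-V(t-\tau)\big).$$
The derivatives $\Psi_U\ge0$ and $\Psi_V\le0$ are locally Lipschitz functions of $(u,v)$. So, for almost every $t$, we may test the inequalities for $u$ and $v$ on $(t-\tau,t)$ with the time-independent functions $\chi^p\Psi_U(t)$ and $-\chi^p\Psi_V(t)$. Divide by $\tau$, integrate in $t$, and let $\tau\to0$. This gives
$$\Big[\int\chi^p\Psi\Big]_{t_1}^{t_2}\le\iint\big(-\chi^pD+p\chi^{p-1}|\nabla\chi|\,|F|\big),\tag{11}$$
where
$$D=A(\nabla u)\cdot\nabla\Psi_U+A(\nabla v)\cdot\nabla\Psi_V,\qquad F=\Psi_UA(\nabla u)+\Psi_VA(\nabla v).$$
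Both vanish almost everywhere on $\{u\le v\}$.

On $\{u>v\}$ put $\xi=\nabla u/u$ and $\eta=\nabla v/v$. Then
$$D=(p-1)J\Big[\gamma s\big(A(\xi)-A(\eta)\big)\cdot(\xi-\eta)+(1-s)\big(|\xi|^p-s|\eta|^p\big)\Big].$$
Let $X=|\xi|^{p/2}$ and $Y=|\eta|^{p/2}$. We have
$$\big(A(\xi)-A(\eta)\big)\cdot(\xi-\eta)\ge\big(|\xi|^{p-1}-|\eta|^{p-1}\big)\big(|\xi|-|\eta|\big)\ge\theta(X-Y)^2.$$
The last step is the Stroock–Varopoulos inequality, which follows by applying Cauchy–Schwarz to $\int_{|\eta|}^{|\xi|}r^{p/2-1}dr$. By (10),
$$D\ge cJ\big[s(X-Y)^2+(X-sY)^2\big]\ge c'u^m(1-s)^N\big(|\xi|^p+s|\eta|^p\big).$$
For the second inequality we used $(1-s)X=(X-sY)-s(X-Y)$ and $(1-s)Y=(X-sY)-(X-Y)$.

On the other hand, $|F|\le d\,u^m(1-s)^{N-1}(|\xi|^{p-1}+s|\eta|^{p-1})$. By Young's inequality, the integrand in (11) is at most $Cu^m(1-s)^{N-p}|\nabla\chi|^p$. Since $1-s\le1-v/u$ and $N-p\ge m$, this is at most $C(u-v)^m|\nabla\chi|^p$. ∎

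**Proof of Theorem 2(i).** The choice $m=p$ is admissible in Proposition 9 precisely when $p>4/3$. Put
$$G(x)=\|(u-v)_+(x,\cdot)\|_{L^p(0,T)}.$$
Approximating $(u-v)_+$ by smooth compactly supported functions shows that $G\in W_0^{1,p}(\Omega)$. The right side of (9) is at most $C\int G^p|\nabla\chi|^p$.

Choose $0\le G_j\in C_0^\infty(\Omega)$ converging to $G$ in $W^{1,p}$ and almost everywhere. For $\varepsilon>0$ take $\chi=\min\{1,G_j/(G+\varepsilon)\}$. Then
$$G|\nabla\chi|\le|\nabla G_j-\nabla G|+(1-\chi)|\nabla G|.$$
Let $t_1\to0$ in (9). The term at $t_1$ tends to zero because $u_0\le v_0$. Next let $j\to\infty$, and then $\varepsilon\to0$. In this limit $\chi\to\mathbf 1_{\{G>0\}}$ almost everywhere. Also $\int G^p|\nabla\chi|^p\to0$, since $\nabla G=0$ almost everywhere on $\{G=0\}$.

Fatou's lemma gives $u(\cdot,t_2)\le v(\cdot,t_2)$ almost everywhere on $\{G>0\}$. On $\{G=0\}$ the same inequality holds by the definition of $G$. By continuity, $u\le v$. ∎

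**Proof of Theorem 2(ii).** We may assume $\alpha<1$. Let $u,v$ be two such solutions, and let $w$ denote either one. Fix $T'<T$ and $z_0\in\partial\Omega\times(0,T')$. Put $b=g(z_0)$, and rotate so that $e$ is the inner normal at $z_0$.

Let $0<\kappa<1/(4C_0)$. Since $\partial\Omega$ is $C^1$, Lemma 4 applies with centre $z_0-\kappa re$ and radius $r/2$ for all $r\le r_\kappa$, where $r_\kappa>0$ does not depend on $z_0$. In $\Omega_T\cap Q_{\kappa r}(z_0)$ it gives
$$(b-Cr^\alpha)_+(1-4C_0\kappa)\le w\le b+Cr^\alpha+4C_0\kappa\sup_{\Omega_T\cap Q_r(z_0)}w.\tag{12}$$
When the left side is nonzero, $g$ is positive on the part of $\partial_p\Omega_T$ in $Q_r(z_0)$. The positivity of $w$ required in Lemma 4(b) then follows from (F2).

First fix $\kappa$ with $4C_0\kappa\le\kappa^\alpha/2$ and iterate the upper bound. This gives
$$\sup_{\Omega_T\cap Q_r(z_0)}w\le C(b+r^\alpha).$$
Now let $\lambda>1$, and insert this estimate into (12) with a new $\kappa$, small in terms of $\lambda$. We obtain $u-\lambda v\le C_\lambda r^\alpha$ in $\Omega_T\cap Q_{\kappa r}(z_0)$. Hence
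$$(u-\lambda v)_+\le C_\lambda\operatorname{dist}(x,\partial\Omega)^\alpha\qquad\text{in }\Omega\times(0,T').$$

Choose $m$ with $(1-2/p)^2<(p-1)/m<\alpha$. Apply (9) to $u$ and $\lambda v$, and let $t_1\to0$. Take a cutoff with $|\nabla\chi|\le C/r$ that equals $1$ where $\operatorname{dist}(x,\partial\Omega)\ge r$. The right side of (9) is $O(r^{\alpha m-p+1})$, which tends to zero with $r$. Thus $u\le\lambda v$ for $t<T'$. Let $\lambda\to1$ and $T'\to T$, and then interchange $u$ and $v$. ∎
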